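# The exact range of validity of the Benjamini–Hochberg bound for correlated Student and Fisher tests

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has long been asked whether the Benjamini–Hochberg (BH) procedure controls the false discovery rate (FDR) for the two-sided $t$-tests and $F$-tests of a Gaussian linear model with an arbitrary design. Recent counterexamples show that it need not do so when the variance is known. We show that estimating the variance creates a sharp transition. With $q$ and $\nu$ degrees of freedom, the bound $\mathrm{FDR}\le\alpha m_0/m$ holds for all designs, all means and all numbers of tests if and only if $\alpha\le\mathbb P(\chi^2_q\ge\chi^2_\nu)$. In the same range we obtain Simes's inequality and control of the false discovery proportion. For $t$-tests, the same threshold is asymptotically sharp for the weaker requirement $\mathrm{FDR}\le\alpha$. Finally, if each test has its own variance estimate, Simes's inequality can fail at every level, even with positive correlations.

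## 1. Introduction

### 1.1. Motivation

When $m_0$ of $m$ hypotheses are true, the procedure of Benjamini and Hochberg (1995) at level $\alpha$ satisfies
$$\mathrm{FDR}\le \alpha m_0/m \tag{1}$$
under independence. Benjamini and Yekutieli (2001) extended (1) to positive regression dependence. This covers one-sided $t$-tests with nonnegative correlations and two-sided $t$-tests with uncorrelated numerators. It does not cover two-sided tests of general regression coefficients, or pairwise comparisons of means; see Williams, Jones and Tukey (1999). For these, one either pays a factor of order $\log m$ or changes the procedure, as in Barber and Candès (2015) and Fithian and Lei (2022).

For two-sided $z$-tests, much has been learned recently. Dobriban (2026) found a model with $\mathrm{FDR}>\alpha$. Lei (2026) showed that the worst ratio $\mathrm{FDR}/\alpha$ diverges as $\alpha\to0$. Wei (2026) bounded the FDR by $O(\alpha\log(1/\alpha))$ and proved the inequality of Simes (1986) up to a factor $e$. Zhang (2026) removed that factor for each fixed $m$, below a nonexplicit level depending on $m$.

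By continuity, each of these counterexamples persists for $t$-tests with enough degrees of freedom. This does not tell us what happens for a given number of degrees of freedom, which is the question studied here. It turns out that small levels, where the inflation is worst for $z$-tests, are exactly those at which (1) always holds.

### 1.2. A monotone factor and main contributions

Delattre and Roquain (2015) asked when an error bound for deterministic thresholds remains valid at the random threshold of a stepwise procedure. Under strong dependence, their answer is to isolate a scalar factor that moves all the $p$-values in the same direction.

A general linear model has no such factor among its numerators. In our proof, a similar role is played by the angle formed by the numerator and the denominator of a single test. As this angle grows, the common denominator shrinks. Beyond a critical angle, this outweighs any adverse correlation. This leads to the following results.

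- We determine exactly the levels at which (1) holds for all correlations bounded by a given $r\le1$ (Theorem 3.2). For $r=1$, the condition is that significance at level $\alpha$ should require a hypothesis sum of squares at least as large as the residual sum of squares.
- In that range, we validate the procedures of Simes, Hochberg, Hommel and Lehmann–Romano, and the directional BH procedure (Corollary 3.3).
- With separate variance estimates, we show that no such range exists, even when all the hypotheses are true (Theorem 3.4).
- For $t$-tests and $\alpha\to0$, we show that the nominal guarantee $\mathrm{FDR}\le\alpha$ is lost at $(2+o(1))\log_2(1/\alpha)$ degrees of freedom (Corollary 4.2).

### 1.3. Multiple testing framework

Fix integers $q,\nu\ge1$. Let $Z_1,\dots,Z_m$ be jointly Gaussian vectors, each distributed as $\mathcal N(0,I_q)$, and put $\Gamma_{ij}=\mathbb E Z_iZ_j^{\top}$. Let $S>0$ be independent of them, with $S^2\sim\chi^2_\nu$. We test $\mu_j=0$ by means of
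$$U_j=\frac{\|\mu_j+Z_j\|}{S},\qquad p_j=\bar G(U_j),\qquad 1\le j\le m. \tag{common}$$
Here $\bar G(u)=\mathbb P(\chi^2_q\ge u^2\chi^2_\nu)$, the two chi-square variables being independent. We write $c(t)=\bar G^{-1}(t)$, $\mathcal H_0=\{j:\mu_j=0\}$ and $m_0=|\mathcal H_0|$.

Thus $\nu U_j^2/q$ is an $F$-statistic, and $q=1$ gives two-sided $t$-tests. In a Gaussian linear model with $\nu$ residual degrees of freedom, $U_j^2$ is the sum of squares of the $j$th hypothesis divided by the residual sum of squares. Every $\mu$ and every positive definite $\Gamma$ arise from some linear model.

For $r\in(0,1]$, we consider the assumption
$$\|\Gamma_{ij}\|_{\mathrm{op}}\le r\qquad\text{for all } i\ne j. \tag{Corr-$r$}$$
It is no restriction when $r=1$. The *critical level* is
$$\alpha^\star(r)=\bar G(\sqrt r)=\mathbb P(\chi^2_q\ge r\chi^2_\nu). \tag{2}$$
Hence $\alpha\le\alpha^\star(r)$ if and only if $c(\alpha)^2\ge r$.

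### 1.4. Step-up procedures and type I error rates

Given critical values $0=\tau_0<\tau_1\le\dots\le\tau_m<1$, the step-up procedure rejects the hypotheses with $p_j\le\tau_R$, where
$$R=\max\{\ell:\#\{j:p_j\le\tau_\ell\}\ge\ell\}.$$
The BH procedure uses $\tau_\ell=\alpha\ell/m$. The false discovery proportion (FDP) is the number of rejected true hypotheses divided by $R\vee1$, and the FDR is its expectation.

Let
$$R_i=\max\{\ell\ge1:1+\#\{j\ne i:p_j\le\tau_\ell\}\ge\ell\}. \tag{3}$$
It is classical that hypothesis $i$ is rejected if and only if $p_i\le\tau_{R_i}$, and that $R=R_i$ in that case. Therefore
$$\mathrm{FDR}=\sum_{i\in\mathcal H_0}\mathbb E\left[\frac{\mathbf 1\{p_i\le\tau_{R_i}\}}{R_i}\right]. \tag{4}$$

## 2. Building a monotone factor

### 2.1. The angle of a test

Fix $i$ and write
$$Z_i=L\,\omega\sin\Theta,\qquad S=L\cos\Theta,$$
with $L>0$, $\|\omega\|=1$ and $\Theta\in(0,\pi/2)$. The variables $L,\omega,\Theta$ are independent, $L^2\sim\chi^2_{q+\nu}$, and $\omega$ is uniform on the unit sphere. The variable $p_i^0=\bar G(\tan\Theta)$ is uniform on $(0,1)$ and equals $p_i$ when $i\in\mathcal H_0$.

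The residuals $Y_j=Z_j-\Gamma_{ji}Z_i$, $j\neq i$, are jointly independent of $(Z_i,S)$. Hence $\Theta$ is independent of $W_i=(L,\omega,(Y_j)_{j\ne i})$, and
$$U_j=\frac{\|y_j+a_j\sin\Theta\|}{\cos\Theta},\qquad y_j=\frac{\mu_j+Y_j}{L},\qquad a_j=\Gamma_{ji}\omega. \tag{5}$$
Both $y_j$ and $a_j$ are functions of $W_i$, and $\|a_j\|\le r$ under (Corr-$r$). Given $W_i$, the model is thus driven by the single factor $\Theta$. For $q=1$, this conditioning is the one used by Fithian and Lei (2022) to calibrate their modified procedure.

### 2.2. Nested balls

The statistic (5) is not monotone in $\Theta$. However, a step-up procedure only compares it with thresholds $c$, and $U_j<c$ means that $y_j$ lies in the open ball
$$B_\theta=B(-a_j\sin\theta,\ c\cos\theta)$$
at $\theta=\Theta$.

**Lemma 2.1.** *If $\|a_j\|\le r$ and $c\tan\theta_0\ge r$, then $B_\theta\subset B_{\theta_0}$ for all $\theta\in[\theta_0,\pi/2)$.*

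Indeed, $r\sin\theta+c\cos\theta$ has a nonpositive derivative on $[\theta_0,\pi/2)$. Hence
$$\|a_j\|(\sin\theta-\sin\theta_0)\le c(\cos\theta_0-\cos\theta),$$
so the center moves by no more than the radius decreases.

In other words, once $\tan\Theta\ge r/c$, an exceedance of $c$ cannot be undone by increasing $\Theta$. The mean $\mu_j$ only enters through the fixed point $y_j$, so this applies to true and false hypotheses alike.

## 3. Finite sample results

### 3.1. An upper bound

**Proposition 3.1.** *In model* (common), *assume* (Corr-$r$). *Consider a step-up procedure with $\tau_\ell\le\alpha\ell/m$ for all $\ell$, and let $\beta=\tau_m\wedge\bar G(r/c(\tau_m))$. Then, for every $\mu$,*
$$\mathrm{FDR}\le\frac{\alpha m_0}{m}\left(1+\log\frac{\tau_m}{\beta}\right).$$
*In particular,* (1) *holds whenever $\tau_m\le\alpha^\star(r)$.*

The proof is in Section 7.1. Two consequences hold outside the critical range. First, the capped critical values $(\alpha\ell/m)\wedge\alpha^\star(r)$ satisfy (1) at every level. Second, for fixed $q$ and $\nu$, the ratio $\mathrm{FDR}/\alpha$ of the BH procedure is bounded uniformly in $m$, $\Gamma$, $\mu$ and $\alpha\le1/2$. By Lei (2026), no such bound exists when the variance is known.

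### 3.2. The critical level

Our main result states that Lemma 2.1 identifies the exact range of (1); see Section 7.2 for the proof.

**Theorem 3.2.** *Let $q,\nu\ge1$, $r\in(0,1]$ and $\alpha\in(0,1)$. In model* (common), *the following are equivalent:*

(i) *the BH procedure at level $\alpha$ satisfies* (1) *for all $m$, all $\mu$ and all $\Gamma$ satisfying* (Corr-$r$);

(ii) $\alpha\le\alpha^\star(r)$.

*The equivalence is unchanged if $\Gamma$ is required to be positive definite.*

### 3.3. Other error rates

**Corollary 3.3.** *In model* (common), *assume* (Corr-$r$) *and $\alpha\le\alpha^\star(r)$.*

(i) *The ordered null $p$-values $p^0_{(1)}\le\dots\le p^0_{(m_0)}$ satisfy Simes's inequality,*
$$\mathbb P\big(\exists k:\ p^0_{(k)}\le\alpha k/m_0\big)\le\alpha.$$
*Hence the procedures of Hochberg (1988) and Hommel (1988) control the family-wise error rate at level $\alpha$.*

(ii) *For $\gamma\in(0,1)$, the step-up procedure with the critical values of Lehmann and Romano (2005),*
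$$\tau_\ell=\frac{\alpha(\lfloor\gamma\ell\rfloor+1)}{m-\ell+\lfloor\gamma\ell\rfloor+1},$$
*satisfies $\mathbb P(\mathrm{FDP}>\gamma)\le\alpha$.*

(iii) *Let $q=1$, and attach to each BH rejection the sign of $\mu_j+Z_j$. The expected proportion of rejections that concern a true hypothesis or carry a wrong sign is at most $\alpha(m+m_0)/(2m)$.*

The bound in (iii) is the one obtained under independence by Benjamini and Yekutieli (2005).

### 3.4. Separate variance estimates

One might suspect that these results come from the heavy tails of Student's distribution. The next theorem, proved in Section 7.3, shows that the common denominator is needed.

**Theorem 3.4.** *Let $n\ge3$ and $\alpha\in(0,1)$. There exist $m$ and a positive definite correlation matrix $\Gamma$ with positive entries such that the following holds. For $n$ independent observations from $\mathcal N(0,\Gamma)$, the $p$-values of the $m$ two-sided one-sample $t$-tests satisfy*
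$$\mathbb P\big(\exists k:\ p_{(k)}\le\alpha k/m\big)>\alpha.$$
*In particular, the BH procedure has $\mathrm{FDR}>\alpha$ although all the hypotheses are true.*

## 4. Asymptotic results

The examples used for Theorem 3.2 have a single true hypothesis. They violate (1), but need not violate $\mathrm{FDR}\le\alpha$. For small $\alpha$, however, this weaker requirement leads to the same threshold. The proofs are in Section 8.

**Theorem 4.1.** *Let $q=1$ and $0<r_0<r\le1$. There is $\alpha_0>0$ with the following property. For every $\alpha\le\alpha_0$ and every $\nu$ such that $c(\alpha)^2\le r_0$, the BH procedure has $\mathrm{FDR}>\alpha$ in some model* (common) *satisfying* (Corr-$r$), *with $\Gamma$ positive definite and a single false hypothesis.*

**Corollary 4.2.** *Let $q=1$ and $\varepsilon\in(0,2)$. For all sufficiently small $\alpha$:*

(i) *if $\nu\le(2-\varepsilon)\log_2(1/\alpha)$, the BH procedure satisfies* (1) *in every model* (common);

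(ii) *if $\nu\ge(2+\varepsilon)\log_2(1/\alpha)$, it has $\mathrm{FDR}>\alpha$ in some model* (common).

## 5. Numerical values

The condition $\alpha\le\alpha^\star(r)$ reads $qF_{q,\nu}(\alpha)\ge r\nu$, where $F_{q,\nu}(\alpha)$ is the upper $\alpha$-quantile of Fisher's distribution. Standard tables give the following largest admissible values of $\nu$.

| Tests | $\alpha=0.05$ | $\alpha=0.01$ |
|---|---|---|
| $t$-tests, any design | 5 | 10 |
| $t$-tests, $r=1/2$ | 9 | 16 |
| $F$-tests, $q=5$, any design | 14 | 20 |
| $F$-tests, $q=10$, any design | 22 | 29 |

The second row covers all pairwise comparisons, and all comparisons with a control, in a balanced one-way layout. At the 5% level, it includes three or four groups measured in triplicate. Also, if $q\ge\nu$, every level $\alpha\le1/2$ is admissible for every design.

## 6. Conclusion and discussion

We have characterized the levels at which the BH bound holds in all Gaussian linear models with given degrees of freedom. For $t$-tests at conventional levels, only a few residual degrees of freedom are allowed, and Theorem 3.2 shows that this limitation cannot be removed.

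Some questions remain open. For the nominal guarantee $\mathrm{FDR}\le\alpha$, we locate the transition only as $\alpha\to0$. We do not claim that $\alpha^\star(r)$ is sharp for Simes's inequality, which may hold at all levels in model (common). That would imply the open conjecture for two-sided $z$-tests. Finally, our counterexamples establish strict violations, but we do not show that they are large.

## 7. Proofs for finite sample results

### 7.1. Proofs of Proposition 3.1 and Corollary 3.3

Fix any index $i$ and condition on $W_i$. By (3) and (5), $R_i=K(p_i^0)$ for a deterministic function $K$, and $p_i^0$ remains uniform.

If $p_i^0\le\beta$, then $\tan\Theta\ge r/c(\tau_m)\ge r/c(\tau_\ell)$ for every $\ell\ge1$. By Lemma 2.1, each indicator $\mathbf 1\{p_j\le\tau_\ell\}$, $j\ne i$, is nonincreasing in $p_i^0$ on $(0,\beta]$. Hence so is $K$.

We conclude with a standard argument for nonincreasing functions; see Blanchard and Roquain (2008). Let $A=\{p\in(0,\beta]:p\le\tau_{K(p)}\}$ and, if $A$ is nonempty, let $s=\sup A$. For $p\le p'$ in $A$, we have $K(p)\ge K(p')\ge mp'/\alpha$. Thus $K\ge ms/\alpha$ on $A\subset(0,s]$, and $\int_A dp/K(p)\le\alpha/m$.

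For $p>\beta$, the inequality $p\le\tau_{K(p)}$ implies $p\le\tau_m$ and $1/K(p)\le\alpha/(mp)$. Altogether,
$$\mathbb E\left[\frac{\mathbf 1\{p_i^0\le\tau_{R_i}\}}{R_i}\,\Big|\,W_i\right]\le\frac\alpha m\left(1+\log\frac{\tau_m}{\beta}\right). \tag{6}$$
Summing over $\mathcal H_0$ and using (4) gives the bound. If $\tau_m\le\alpha^\star(r)$, then $r/c(\tau_m)\le c(\tau_m)$, so $\beta=\tau_m$. This proves Proposition 3.1.

For Corollary 3.3(i), apply the proposition to the true hypotheses alone, for which the FDR is the probability of at least one rejection. The procedures of Hochberg and Hommel can reject a true hypothesis only on that event.

Part (ii) follows from Proposition 3.1(ii) of Delattre and Roquain (2015), a result due to Guo, He and Sarkar (2014). It states that the displayed step-up procedure has $\mathbb P(\mathrm{FDP}>\gamma)\le\alpha$ whenever the null $p$-values satisfy Simes's inequality at level $\alpha$.

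For (iii), suppose that $\mu_i>0$ and that $i$ is rejected with $\mu_i+Z_i<0$. Then $\omega=-1$ and $|Z_i|\ge|\mu_i+Z_i|$, so $p_i^0\le p_i\le\tau_{R_i}$. The event $\{\omega=-1\}$ is determined by $W_i$ and has probability $1/2$. By (6), index $i$ contributes at most $\alpha/(2m)$. The case $\mu_i<0$ is symmetric, and each true hypothesis contributes at most $\alpha/m$. ∎

### 7.2. Proof of Theorem 3.2

Proposition 3.1 shows that (ii) implies (i). Conversely, put $c=c(\alpha)$ and assume $c^2<r$. Decreasing $r$ slightly if necessary, we may suppose $r<1$. Let $\sigma^2=1-r^2$. Choose $m\ge3$ so large that $\alpha'=\alpha(m-1)/m$ satisfies
$$c<c':=c(\alpha')<r/c.$$

Let $Z_2=rZ_1+\sigma N$, where $Z_1,N,Z_3,\dots,Z_m$ are independent standard Gaussian vectors. Take $\mu_1=0$ and $\mu_2=Me$, where $e$ is a fixed unit vector. Let $\|\mu_j\|\to\infty$ for $j\ge3$. With probability tending to one, $R_1=m-\mathbf 1\{U_2<c\}$. By (4), the FDR tends to
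$$\frac{\alpha-A-B}{m}+\frac{A}{m-1}=\frac\alpha m+\frac1m\left(\frac{A}{m-1}-B\right), \tag{7}$$
where
$$A=\mathbb P(U_2<c,\ U_1\ge c'),\qquad B=\mathbb P(U_2<c,\ c\le U_1<c').$$
Since $m_0=1$, it suffices to prove that $B=o(A)$ as $M\to\infty$.

By (5), $U_2<c$ is equivalent to
$$\|y+r\omega\sin\Theta\|<c\cos\Theta,\qquad y=(Me+\sigma N)/L, \tag{8}$$
where $y$, $\omega$ and $U_1=\tan\Theta$ are independent. The function $g(u)=(c+ru)/\sqrt{1+u^2}$ is strictly increasing on $[0,r/c]$. Put $g_0=g(c')$.

*Upper bound on $B$.* On the event defining $B$, (8) gives $\|y\|<g_0$, and hence $M<g_0L-\sigma\langle N,e\rangle$. By the Cauchy–Schwarz inequality,
$$B\le\mathbb P\left(\chi^2_{q+\nu+1}>\frac{M^2}{g_0^2+\sigma^2}\right)=\exp\left(-\frac{(1+o(1))M^2}{2(g_0^2+\sigma^2)}\right).$$

*Lower bound on $A$.* Fix $u_1=\tan\theta_1\in(c',r/c)$. Choose $g_1\in(g_0,g(u_1))$ so close to $g(u_1)$ that $|g_1-r\sin\theta_1|<c\cos\theta_1$. Then (8) holds when $(U_1,\omega,y)$ lies in a fixed neighborhood of $(u_1,-e,g_1e)$. Therefore
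$$A\ge\delta\,\mathbb P(\|y-g_1e\|<\delta)$$
for some $\delta>0$ that does not depend on $M$.

Put $h=M/(g_1^2+\sigma^2)$. On the event $\{|L-g_1h|\le1,\ \|N+\sigma he\|\le1\}$, we have $y=g_1e+O(1/M)$. The densities of $L$ and $N$ then give
$$A\ge\exp\left(-\frac{(1+o(1))M^2}{2(g_1^2+\sigma^2)}\right).$$
Since $g_1>g_0$, we obtain $B=o(A)$. Thus (7) exceeds $\alpha/m$ for some finite $M$, and so does the FDR when $\mu_3,\dots,\mu_m$ are large enough. ∎

### 7.3. Proof of Theorem 3.4

Put $\nu=n-1\ge2$. After a rotation of $\mathbb R^n$, the $j$th data column is $X_j=(Z_j,V_j)\in\mathbb R\times\mathbb R^\nu$, and the rows are still independent $\mathcal N(0,\Gamma)$ vectors. With $y_j=V_j/Z_j$, we have $p_j=F(\|y_j\|)$, where $F$ is increasing and $F(s)\sim\kappa s^\nu$ as $s\to0$, for some $\kappa>0$.

For weights $w_j>0$, write $w(J)=\sum_{j\in J}w_j$ and define
$$E(w)=\Big\{\exists J\ne\varnothing:\ \max_{j\in J}p_j\le w(J)\Big\}.$$
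If column $j$ is repeated $n_j$ times among $m$ columns, the Simes event is $E(w)$ with $w_j=\alpha n_j/m$. We first find three columns and small weights such that $\mathbb P(E(w))>w_1+w_2+w_3$.

*Step 1: reduction to a volume.* Let $X_1$ and $X_3$ have correlation $\rho\in(0,1)$, and put $X_2=(X_1+X_3)/\sqrt{2+2\rho}$. Then
$$y_2=\vartheta y_1+(1-\vartheta)y_3,\qquad \vartheta=Z_1/(Z_1+Z_3).$$
Take $w=t(\varepsilon,1,\varepsilon)$ with $\varepsilon\le1/2$. We can write
$$\mathbf 1_{E(w)}-\sum_j\mathbf 1\{p_j\le w_j\}=\Delta(p_1/t,p_2/t,p_3/t).$$
The function $\Delta$ does not depend on $t$, is bounded, and vanishes unless at least two of its arguments are at most $2$.

Given $(Z_1,Z_3)$, the pair $(y_1,y_3)$ has a Gaussian density. Its maximum, attained at the origin, is $C_\rho|Z_1Z_3|^\nu$. Rescaling by $(t/\kappa)^{1/\nu}$ gives, as $t\to0$,
$$t^{-2}\big\{\mathbb P(E(w))-t(1+2\varepsilon)\big\}\longrightarrow C_\rho\kappa^{-2}\,\mathbb E\big[|Z_1Z_3|^\nu I(\vartheta)\big], \tag{9}$$
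where
$$I(\vartheta)=\iint\Delta\big(\|y_1\|^\nu,\|\vartheta y_1+(1-\vartheta)y_3\|^\nu,\|y_3\|^\nu\big)\,dy_1\,dy_3.$$
Dominated convergence applies because, for small $t$, the rescaled integrand is supported in a fixed set of volume $O(1+|\vartheta|^{-\nu}+|1-\vartheta|^{-\nu})$. Multiplied by $|Z_1Z_3|^\nu$, this volume is $O((|Z_1|+|Z_3|)^{2\nu})$.

The same bound and the continuity of $I$ at $1/2$ show that the expectation in (9) tends to $I(1/2)\,\mathbb E|Z_1|^{2\nu}$ as $\rho\to1$. It is thus enough to prove that $I(1/2)>0$ for small $\varepsilon$.

*Step 2: the sign of the volume.* Let $y_2=(y_1+y_3)/2$ and $x_j=\|y_j\|^\nu$, so that $x_2\le x_1\vee x_3$. For $j\in\{1,3\}$, put
$$E_j=\{x_j\le\varepsilon\}\cup\{x_2\le1\}\cup\{x_j\vee x_2\le1+\varepsilon\},$$
and $\Delta_j=\mathbf 1_{E_j}-\mathbf 1\{x_j\le\varepsilon\}-\mathbf 1\{x_2\le1\}$. Define also
$$P=\{x_1\vee x_3\le1+2\varepsilon\}\setminus(E_1\cup E_3),\qquad Q=\{x_1\vee x_3\le1+\varepsilon,\ x_2>1\}.$$
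The rejection region is $E_1\cup E_3\cup P$, and $E_1\cap E_3$ is the disjoint union of $\{x_2\le1\}$ and $Q$. Hence
$$\Delta=\Delta_1+\Delta_3+\mathbf 1_P-\mathbf 1_Q.$$
Since $(y_j,y_2)$ are linear coordinates, the image of $dy_1dy_3$ under $(x_j,x_2)$ is a multiple of Lebesgue measure on $(0,\infty)^2$. Moreover, $\Delta_j$ is the indicator of $(\varepsilon,1+\varepsilon]\times(1,1+\varepsilon]$ minus that of $[0,\varepsilon]\times[0,1]$. Its integral is therefore zero, and $I(1/2)=\mathrm{vol}(P)-\mathrm{vol}(Q)$.

Consider the disjoint sets
$$P'=\{x_1\vee x_3\le1+2\varepsilon,\ x_2>1+\varepsilon\},$$
$$P''=\{1+\varepsilon<x_1,x_3\le1+2\varepsilon,\ 1<x_2\le1+\varepsilon\}.$$
Let $\varphi$ be the angle between $y_1$ and $y_3$. Write $x_j=1+\varepsilon s_j$ and $\psi=\nu\varphi^2/(8\varepsilon)$. The identity
$$\|y_2\|^2=\tfrac14(\|y_1\|+\|y_3\|)^2-\|y_1\|\|y_3\|\sin^2(\varphi/2)$$
shows that $s_1,s_3,\psi$ stay bounded on $Q\cup P'\cup P''$ as $\varepsilon\to0$. It also shows that, uniformly on that set,
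$$s_2=(s_1+s_3)/2-\psi+o(1).$$
In particular, $x_1,x_3>\varepsilon$ there, so $P'\cup P''\subset P$ for small $\varepsilon$.

The volume element is proportional to $\sin^{\nu-2}\varphi\,dx_1dx_3d\varphi$. After division by a common constant times $\varepsilon^{(\nu+3)/2}$, the volumes of $Q,P',P''$ converge to the measures of their limiting sets under $\psi^{(\nu-3)/2}ds_1ds_3d\psi$. The limit of $P'$ is the translate of the limit of $Q$ by $(1,1,0)$, so these two have the same finite measure. The limit of $P''$ has positive measure. Hence $I(1/2)>0$ for small $\varepsilon$.

*Step 3: an arbitrary level.* We now have three columns and weights of total $\alpha_1<\alpha$ with $\mathbb P(E(w))>\alpha_1$. Define $b\in(0,1)$ by $1-\alpha=(1-b)(1-\alpha_1)$.

Among $m$ columns, take $\lfloor m(1-b)w_j/\alpha\rfloor$ copies of column $j$, for $j=1,2,3$. Let the remaining columns be independent of these and of each other. Giving each column the weight $\alpha/m$, the independent block has total weight $b_m\to b$. By the equality of Simes (1986) for independent uniform variables, the probability that no subset of this block causes a rejection is $1-b_m$.

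On $E(w)$, there are almost surely $J$ and $s$ with $\max_Jp_j<s<w(J)$. By the Glivenko–Cantelli theorem, the total weight of the columns with $p$-value at most $s$ is at least $(1-b)w(J)+bs-o(1)$. This exceeds $s$ for large $m$, so the Simes test rejects. By independence,
$$\limsup_{m\to\infty}\mathbb P(\text{no rejection})\le(1-b)\{1-\mathbb P(E(w))\}<1-\alpha.$$

Fix a large $m$. The rejection probability is continuous in $\Gamma$, because each $p$-value is uniform. Mixing $\Gamma$ with a small multiple of the equicorrelation matrix with parameter $1/2$ makes it positive definite with positive entries, and preserves the strict inequality. ∎

## 8. Proofs for asymptotic results

### 8.1. A tail estimate

Let $q=1$. Under the null, $U$ has a density proportional to $(1+u^2)^{-(\nu+1)/2}$. Put $\Lambda(u)=\frac\nu2\log(1+u^2)$. Then $\Lambda(U)$ has a density proportional to $e^{-\lambda}k(\lambda)$, where $k(\lambda)=(1-e^{-2\lambda/\nu})^{-1/2}$.

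The function $k$ is decreasing and $\sqrt\lambda\,k(\lambda)$ is increasing. Hence, for $\lambda>0$ and $s\ge0$,
$$e^{-s}(1+s/\lambda)^{-1/2}\le\frac{\mathbb P(\Lambda(U)\ge\lambda+s)}{\mathbb P(\Lambda(U)\ge\lambda)}\le e^{-s}. \tag{10}$$

### 8.2. Proof of Theorem 4.1

Fix $a\in(r_0,r)$ and put $b=\sqrt{1-a^2}$. Let $c=c(\alpha)$ and $z=c\sqrt\nu$. The Student quantile $z$ is at least the corresponding Gaussian quantile, so $z\to\infty$ as $\alpha\to0$. Also $\nu\ge z^2$. All estimates below are uniform over the $\nu$ allowed in the theorem, and $\delta$ denotes positive constants depending only on $a$ and $r_0$.

Take $m=\lceil z^2\rceil$ and $Z_i=aZ_m+b\xi_i$ for $i<m$, where $Z_m,\xi_1,\dots,\xi_{m-1}$ are independent standard Gaussian variables. Only $\mu_m=\mu$ is nonzero. This is a one-factor configuration of the kind used for $z$-tests by Dobriban (2026), Lei (2026) and Wei (2026).

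Put $w=\alpha/m$ and
$$c_2=c(2w)<c_1=c(w)<c_0=c(w/2)<\bar u=c(we^{-z}).$$
By (10), $\Lambda(\bar u)-\Lambda(c)\le z+\log m\le2z$. This gives $\bar u^2-c^2=O(z/\nu)=O(c^2/z)$, so all four numbers equal $c(1+o(1))$.

Since $\Lambda(c)\ge z^2/3$, the lower bound in (10) gives $\Lambda(c_0)-\Lambda(c_1)\ge1/2$. As $\Lambda'(u)\le\nu u$, it follows that
$$c_0-c_1\ge1/(4z\sqrt\nu). \tag{11}$$

*Step 1: two true hypotheses are rarely rejected together.* Given $U_1=u\le\bar u$, (5) yields $U_2\le a^2u+\sqrt{1+u^2}\,|N|/L$, with $N$ standard Gaussian and independent of $L$. Thus $U_2\ge c$ forces $|N|/L\ge\delta c$. This has probability at most
$$\mathbb P(L\le\sqrt\nu/2)+\mathbb P(|N|\ge\delta z/2)=O(e^{-\delta z^2}).$$
Adding the conditional probability that $U_1>\bar u$, we get $\mathbb P(p_2\le\alpha\mid p_1\le2w)=O(e^{-z})$.

When no other true hypothesis has a $p$-value at most $\alpha$, we have $R_1=1+\mathbf 1\{p_m\le2w\}$. By (4) and symmetry,
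$$\mathrm{FDR}\ge(m-1)\,w\,\{1+D-O(me^{-z})\}, \tag{12}$$
where
$$D=\mathbb P(U_m<c_2\mid U_1\ge c_1)-\mathbb P(U_m<c_2\mid U_1\ge c_2).$$
With $H(u)=\mathbb P(U_m<c_2\mid U_1=u)$, this reads
$$2D=\mathbb E[H(U_1)\mid U_1\ge c_1]-\mathbb E[H(U_1)\mid c_2\le U_1<c_1]. \tag{13}$$

*Step 2: the shape of $H$.* Let $g(u)=(c_2+au)/\sqrt{1+u^2}$. On $[c_2,\bar u]$, we have
$$g'(u)=\frac{a-c_2u}{(1+u^2)^{3/2}}\ge\delta, \tag{14}$$
because $c_2u\le r_0+o(1)$ and $r_0<a$. Choose $\mu=\sqrt\nu\,g(c_1)$, and let $\Psi$ be the distribution function of $y=(\mu+bN)/L$.

Given $U_1=u=\tan\theta$, (5) shows that $U_m<c_2$ if and only if $y$ lies in the interval with endpoints $-a\omega\sin\theta\pm c_2\cos\theta$. For $\omega=-1$, the upper endpoint is $g(u)$. Put $\kappa=(1+c^2)^{-1/2}\geq 2^{-1/2}$. For $u\in[c_2,\bar u]$, the other three endpoints are at most $(1-a+o(1))\kappa c\le\kappa c$.

Since $\mu=(1+a+o(1))\kappa z$, we have
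$$\Psi(\kappa c)\le\mathbb P\big(L>(1+a/2)\sqrt\nu\big)+\mathbb P(bN<-a\kappa z/3)=O(e^{-\delta z^2}).$$
Hence $H(u)=\frac12\Psi(g(u))+O(e^{-\delta z^2})$ on $[c_2,\bar u]$. On that interval, $\Psi\circ g$ is increasing by (14). Given $U_1\ge c_1$, the events $\{U_1\ge c_0\}$ and $\{U_1>\bar u\}$ have probabilities $1/2$ and $e^{-z}$. So (13) gives
$$D\ge\tfrac18\{\Psi(g(c_0))-\Psi(g(c_1))\}-O(e^{-z}). \tag{15}$$

*Step 3: conclusion.* Writing $\phi$ for the standard Gaussian density,
$$\Psi'(x)=b^{-1}\,\mathbb E\big[L\,\phi((xL-\mu)/b)\big].$$
The event $\{|L-\sqrt\nu|\le1\}$ has probability bounded away from zero. On it, $|xL-\mu|\le4$ whenever $|x-g(c_1)|\le\nu^{-1/2}$. Thus $\Psi'(x)\ge\delta\sqrt\nu$ for such $x$.

By (11) and (14), $g(c_0)-g(c_1)\ge\delta/(z\sqrt\nu)$, and (15) yields $D\ge\delta/z$. Substituting in (12),
$$\mathrm{FDR}\ge\alpha\,(1-z^{-2})\{1+\delta/z-O(z^2e^{-z})\}>\alpha$$
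for large $z$. ∎

### 8.3. Proof of Corollary 4.2

The normalizing constant of the density of $U$ is of order $\sqrt\nu$. Integrating over $[1,1+1/\nu]$ gives $\alpha^\star(1)\ge\delta\nu^{-1/2}2^{-\nu/2}$ for an absolute constant $\delta>0$. In case (i), this is at least $\delta\alpha^{1-\varepsilon/2}(2\log_2(1/\alpha))^{-1/2}$, which exceeds $\alpha$ for small $\alpha$. Theorem 3.2 then applies.

Letting $\lambda\to0$ in (10) gives $\alpha\le(1+c(\alpha)^2)^{-\nu/2}$. In case (ii), it follows that $c(\alpha)^2\le2^{2/(2+\varepsilon)}-1<1$, and Theorem 4.1 applies with $r=1$. ∎
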